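\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Bubble towers in the fractional heat equation]{Bubble towers in the fractional heat equation with critical exponent: sharp existence range and classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
\[
u_t=-(-\Delta)^su+|u|^{\frac{4s}{n-2s}}u\quad\text{in }\R^n,\qquad 0<s\le1,\quad n>2s.
\]
Cai, Wang, Wei and Yang constructed bubble towers as $t\to\pm\infty$ for $n>6s$ and $s<1$. We prove that, in either time direction, a tower of $k\ge2$ bubbles exists if and only if $n\ge6s$. We also classify the towers without assuming symmetry. Forward towers have alternating signs, and backward towers are positive or negative solutions. The scales are explicit powers of $|t|$ if $n>6s$ and iterated exponentials if $n=6s$. In the classification for $n=6s$, forward data are taken in $H^s$, and radial symmetry is assumed in the single case $(n,s)=(6,1)$.
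\end{abstract}
\maketitle

\section{Introduction}

We study solutions of the fractional heat equation with critical exponent
\begin{equation}\label{eq}
u_t=-(-\Delta)^su+|u|^{p-1}u,\qquad x\in\R^n,\qquad p=\frac{n+2s}{n-2s},
\end{equation}
which concentrate at several separated scales as $t\to+\infty$ or $t\to-\infty$. We assume $n>2s$ and $0<s\le1$, so the classical equation is included. A solution is a function in $C_t\dot H^s$ which is bounded on compact time intervals and satisfies Duhamel's formula. The energy
\[
J(u)=\frac12\int_{\R^n}|(-\Delta)^{\frac s2}u|^2-\frac1{p+1}\int_{\R^n}|u|^{p+1}
\]
satisfies $\frac{d}{dt}J(u)=-\int u_t^2$. By \cite{CLO,Li}, the positive steady states are the bubbles
\[
U_{\mu,\xi}(x)=\mu^{-m}U\Big(\frac{x-\xi}{\mu}\Big),\qquad U(y)=\frac{\alpha_{n,s}}{(1+|y|^2)^{m}},\qquad m:=\frac{n-2s}{2}.
\]

When $s=1$ and $n\ge7$, del Pino--Musso--Wei \cite{dPMW} constructed sign-changing towers of bubbles as $t\to+\infty$, and Sun--Wei--Zhang \cite{SWZ} constructed positive ones as $t\to-\infty$. The radial forward problem for $s=1$ has since been studied in every dimension, starting from the soliton resolution of Aryan \cite{Ar}. K.~Kim--Merle \cite{KM1} classified the $\dot H^1$-bounded radial solutions for $n\ge7$. T.~Kim \cite{K} excluded radial towers for $n=3,4,5$. Jeong--T.~Kim \cite{JK} classified and constructed them for $n=6$, where the rates are iterated exponentials. Without symmetry and for $n\ge7$, Collot--Merle--Rapha\"el \cite{CMR} described the dynamics near one bubble, and K.~Kim--Merle \cite{KM2} obtained rigidity results for several bubbles whose centers tend to distinct points.

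When $0<s<1$, infinite time blow-up at distinct points of a bounded domain was obtained in \cite{MSWZZ}. The only result on towers that we know is due to Cai--Wang--Wei--Yang \cite{CWWY}. For $n>6s$ they used the inner-outer gluing method to construct a forward tower with alternating signs and a positive backward tower. Both have concentric bubbles with scales of order $|t|^{-\alpha_j}$, where
\begin{equation}\label{alpha}
\alpha_j=\frac1{2s}\Big(\frac{n-2s}{n-6s}\Big)^{j-1}-\frac1{2s}.
\end{equation}

This leaves two questions: whether the condition $n>6s$ is needed, and whether other signs or rates can occur. To state the answers, we call a solution on $[0,\infty)$ a \emph{forward $k$-tower} if there are signs $\iota_j\in\{\pm1\}$, scales $\mu_j(t)>0$ and centers $\xi_j(t)\in\R^n$ such that, as $t\to+\infty$,
\begin{equation}\label{tower}
\Big\|u(t)-\sum_{j=1}^k\iota_jU_{\mu_j(t),\xi_j(t)}\Big\|_{\dot H^s}\to0,\qquad
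\frac{\mu_j}{\mu_{j-1}}\to0,\qquad \frac{|\xi_j-\xi_{j-1}|}{\mu_{j-1}}=O(1)\quad(2\le j\le k).
\end{equation}
A solution on $(-\infty,0]$ satisfying \eqref{tower} as $t\to-\infty$ is a \emph{backward $k$-tower}. No symmetry and no rate of convergence are assumed. Our first result gives the exact range of existence.

\begin{theorem}\label{th1}
Let $0<s\le1$, $n>2s$ and $k\ge2$.
\begin{itemize}
\item[(a)] If $n\ge6s$, then \eqref{eq} has a radial forward $k$-tower with $u(0)\in H^s$, and a radial positive backward $k$-tower. Both satisfy $\xi_j\equiv0$ and $\mu_1\to1$.
\item[(b)] If $n<6s$, then \eqref{eq} has neither a forward nor a backward $k$-tower.
\end{itemize}
\end{theorem}

The second result describes the towers. Let $\log^{(i)}$ be the $i$-fold logarithm, and put
\[
Z_a=\partial_{y_a}U\quad(1\le a\le n),\qquad Z_{n+1}=mU+y\cdot\nabla U,\qquad \kappa=m\,\frac{\int U^p}{\int Z_{n+1}^2}.
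\]

\begin{theorem}\label{th2}
Let $0<s\le1$, $n\ge6s$, $k\ge2$, and let $u$ be a forward or backward $k$-tower. If $n=6s$ and $u$ is a forward tower, assume $u(0)\in L^2$. If $(n,s)=(6,1)$, assume that $u$ is radial. Then the following hold as $|t|\to\infty$.
\begin{itemize}
\item[(i)] In the forward case $\iota_j=(-1)^{j-1}\iota_1$. In the backward case all $\iota_j$ are equal and $\iota_1u>0$.
\item[(ii)] There are $L>0$ and $\xi_1^*,\xi^*\in\R^n$ such that $\mu_1\to L$, $\xi_1\to\xi_1^*$, and $\xi_j\to\xi^*$ for all $j\ge2$. We set
\[
c_2=\kappa\,U\Big(\frac{\xi^*-\xi_1^*}{L}\Big),\qquad c_j=\kappa\,U(0)\quad(j\ge3).
\]
\item[(iii)] If $n>6s$, then for $2\le j\le k$ we have $|\xi_j-\xi^*|=o(\mu_j)$ and
\[
\mu_j(t)=(1+o(1))\beta_j|t|^{-\alpha_j},\qquad\text{where }\ \beta_1=L,\quad \beta_j=(\alpha_j/c_j)^{\frac2{n-6s}}\beta_{j-1}^{\frac{n-2s}{n-6s}}.
\]
\item[(iv)] If $n=6s$, then for $2\le j\le k$,
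\[
\log^{(j-1)}\big(\mu_j(t)^{-2s}\big)=\big(2sc_2L^{-2s}+o(1)\big)|t|.
\]
\item[(v)] $\|u(t)-\sum_j\iota_jU_{\mu_j,\xi_j}\|_{L^\infty}=o(\mu_k^{-m})$. In particular $\|u(t)\|_{L^\infty}=(U(0)+o(1))\mu_k^{-m}$.
\end{itemize}
\end{theorem}

For example, the equation $u_t+\sqrt{-\Delta}\,u=|u|u$ in $\R^3$ has $n=6s$ and $\kappa=U(0)=2$. It has towers of every height, with $\mu_2=e^{-(4+o(1))|t|}$, $\mu_3=\exp(-e^{(4+o(1))|t|})$, and so on.

\begin{remark}
For $s<1$, the only part of these theorems that we know to be in the literature is existence for $n>6s$ \cite{CWWY}. The gluing construction there also gives weighted pointwise bounds on the remainder, which we do not pursue.

For $s=1$, the radial forward statements are contained in \cite{dPMW,KM1,K,JK}, and backward existence for $n\ge7$ is in \cite{SWZ}. The case of two forward bubbles with $\xi^*\ne\xi_1^*$ and $n\ge7$ is covered by \cite{KM2}. The remaining cases appear to be new also for $s=1$. They include the classification of non-radial towers with colliding centers, which by (ii) means every tower with $k\ge3$. They also include non-radial nonexistence for $n=3,4,5$, the classification of backward towers, and the existence of backward towers for $n=6$.
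\end{remark}

\begin{remark}
We do not prove soliton resolution for $s<1$, and we do not treat finite time blow-up. Some decay assumption is to be expected in the forward case $n=6s$: for $(n,s)=(6,1)$, a general $\dot H^1$ tail can prevent $\mu_1$ from converging \cite{JK}.
\end{remark}

Our proofs use modulation and energy dissipation, following \cite{CMR,KM1}, where the scales are also corrected by a projection of the remainder. From \cite{K,JK} we borrow the observation that the leading tail of the suitably normalized scaling mode does not depend on the scale, and from \cite{K} the idea of looking at the two innermost bubbles when $n<6s$. A cut-off correction of the largest scale in the borderline dimension is used in \cite{JK}, following \cite{GNT}. The choice of initial data by a topological argument is classical; see for instance \cite{CMM}. The main new points are the following.
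\begin{itemize}
\item[(1)] In high dimensions the interaction between bubbles is not directly controlled by the dissipation, and \cite{KM1,KM2} construct modified profiles for this reason. We keep the plain sum of bubbles, and instead add to the energy a signed combination of small powers of the ratios $\mu_j/\mu_{j-1}$. This gives a strict Lyapunov functional for every $n\ge6s$ and every choice of signs. It yields both the classification and the constructions, in both time directions.
\item[(2)] We always test the equation against exact elements of the kernel, and we cut off only inside pairings with a time derivative. Hence no commutator of $(-\Delta)^s$ with a cut-off function appears.
\item[(3)] For $n<6s$ we estimate the remainder in $L^{p(p+1)}$. This covers the range $n\le4s$, where $Z_{n+1}\notin L^2$, and needs no symmetry.
\end{itemize}
Section 2 contains the ansatz and the linear theory. In Sections 3 and 4 we derive the equations for the parameters and the Lyapunov functional. Theorem \ref{th2} is proved in Section 5, and Theorem \ref{th1} in Sections 6 and 7. The interaction integrals and the facts we need about the heat flow are in Appendices A and B.

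We end with some notation. We write $A=(-\Delta)^s$, $f(u)=|u|^{p-1}u$ and $\langle y\rangle=\sqrt{1+|y|^2}$. The norms of $\dot H^s$ and $L^r$ are $\|\cdot\|$ and $\|\cdot\|_r$, and $\ip\cdot\cdot$ is the $L^2$ pairing. We write $a\lesssim b$ if $a\le Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. The function $\chi$ is smooth and radial, equal to $1$ on $B_1$ and supported in $B_2$. We often use
\[
n=2m+2s,\qquad m(p-1)=2s,\qquad m(p+1)=n,\qquad n\ge6s\iff m\ge2s\iff p\le2.
\]

\section{The ansatz and the linear problem}

In this section $n>2s$ is arbitrary. Given signs, scales and centers, put $y_j=(x-\xi_j)/\mu_j$ and
\[
U_j=\iota_j\mu_j^{-m}U(y_j),\qquad Z_{j,a}=\iota_j\mu_j^{-m}Z_a(y_j),\qquad \bar U=\sum_{j=1}^kU_j.
\]
For $j\ge2$ put
\[
\lambda_j=\frac{\mu_j}{\mu_{j-1}},\qquad \zeta_j=\frac{\xi_j-\xi_{j-1}}{\mu_{j-1}},\qquad \sigma_j=\iota_j\iota_{j-1}.
\]
Note that $AZ_{j,a}=f'(U_j)Z_{j,a}$. Fix $K\ge1$. Let $\cV$ be the set of $u\in\dot H^s$ which can be written as
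\begin{equation}\label{dec}
u=\bar U+\varphi,\qquad \ip{\varphi}{AZ_{j,a}}=0\ \text{ for all }j,a,\qquad \|\varphi\|<\delta,\quad\lambda_j<\delta,\quad|\zeta_j|<K.
\end{equation}
Constants may depend on $n,s,k,K$ but not on $\delta$, and $\delta$ is chosen small in terms of them. We write $o(1)$ for a quantity that tends to zero with $\|\varphi\|+\sum\lambda_j$. Since $|\xi_j-\xi_k|\le2K\mu_j$,
\begin{equation}\label{w}
|Z_{j,a}|\lesssim|U_j|\approx w_j:=\frac{\mu_j^m}{(\mu_j+\rho)^{2m}},\qquad\text{where }\rho:=|x-\xi_k|.
\end{equation}

The following decomposition lemma is standard; compare \cite{BC}.

\begin{lemma}\label{le-dec}
The set $\cV$ is open and the representation \eqref{dec} is unique. The signs are locally constant, and $\mu_j,\xi_j$ are $C^1$ functions of $u$. If $u$ is a $k$-tower and $K$ is large, then $u(t)\in\cV$ for large $|t|$. In that case $\|\varphi(t)\|\to0$, and the parameters $\mu_j,\xi_j$ in \eqref{dec} differ from those in \eqref{tower} by $o(\mu_j)$.
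\end{lemma}

\begin{proof}
By \eqref{A1}, the derivatives of $\ip{u-\bar U}{AZ_{j,a}}$ with respect to $\mu_i\partial_{\xi_i}$ and $\mu_i\partial_{\mu_i}$ form a fixed positive diagonal matrix up to $o(1)$. The inverse function theorem gives existence, local uniqueness and regularity, on a neighborhood whose size is uniform in the scaled parameters.

It remains to see that two representations have the same signs and, for small $\delta$, nearby scaled parameters. Take a sequence with $\delta\to0$, rescale to one bubble of the first representation, and pass to the weak limit. This bubble must agree in the limit with a bubble of the second representation. The ordering of the scales matches the indices.
\end{proof}

By uniqueness, $\xi_j=0$ when $u$ is radial. From now on $u$ is a solution with $u(t)\in\cV$. Since $u_t\in C_t\dot H^{-s}$, the parameters are $C^1$ in time. The equation reads
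\begin{equation}\label{phi}
u_t=-A\varphi+V\varphi+I,\qquad I:=f(\bar U)-\sum_jf(U_j),\qquad V:=\int_0^1f'(\bar U+\omega\varphi)\,d\omega.
\end{equation}
By \eqref{A3}, we have $\|V-\sum_j f'(U_j)\|_{n/2s}=o(1)$. The orthogonality conditions give
\begin{equation}\label{proj}
\ip{u_t}{Z_{j,a}}=\ip{I}{Z_{j,a}}+\ip{(V-f'(U_j))\varphi}{Z_{j,a}}.
\end{equation}

\begin{lemma}\label{le-rough}
Let $M_j=(|\dot\mu_j|+|\dot\xi_j|)/\mu_j$. Then $M_k\lesssim\mu_k^{-s}\|u_t\|_2$. If $n>4s$, then $M_j\lesssim\mu_j^{-s}\|u_t\|_2$ for all $j$, and $\|\varphi_t\|_2\lesssim\|u_t\|_2$.
\end{lemma}

\begin{proof}
We have $\partial_tU_j=-\mu_j^{-1}\big(\dot\mu_jZ_{j,n+1}+\sum_{a\le n}\dot\xi_{j,a}Z_{j,a}\big)$. Differentiating the orthogonality conditions and using \eqref{A1}, we get
\[
M_j\lesssim\mu_j^{-s}\|u_t\|_2+\|\varphi\|M_j+\sum_{i\ne j}\min\Big\{\frac{\mu_i}{\mu_j},\frac{\mu_j}{\mu_i}\Big\}^mM_i.
\]
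Summing over $j$ gives the first bound. If $n>4s$, then $m>s$, so we may multiply by $\mu_j^s$ before summing. In that case also $\|\partial_tU_j\|_2\lesssim\mu_j^sM_j$, which gives the last bound.
\end{proof}

We use the following known fact \cite{CFW,DPS}. The problem $A\phi=\nu U^{p-1}\phi$ in $\dot H^s$ has discrete spectrum. Its two lowest eigenvalues are $1$ and $p$, with eigenspaces $\R U$ and $\mathrm{span}\{Z_1,\dots,Z_{n+1}\}$. Define
\[
e_j=\ip{\varphi}{AU_j}=\ip{\varphi}{f(U_j)},\qquad e=(e_1,\dots,e_k),\qquad \cQ(\varphi)=\|\varphi\|^2-\sum_j\int f'(U_j)\varphi^2.
\]

\begin{proposition}\label{pro-lin}
{\rm(a)} There are $c,C>0$ such that $\cQ(\varphi)\ge c\|\varphi\|^2-C|e|^2$.

{\rm(b)} Let $0<\theta\le s$ and $\theta<m$, and put $r=\frac n{m-\theta}$, $r_*=\frac n{m+2s-\theta}$. Then
\[
\|\varphi\|_r\lesssim\|u_t\|_{\dot H^{\theta-s}}+\|I\|_{r_*}.
\]
\end{proposition}

\begin{proof}
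(a) Suppose not. Then there is a sequence with all $\lambda_j\to0$, $\|\varphi\|=1$, $e\to0$ and $\limsup\cQ(\varphi)\le0$. Along a subsequence, $\mu_j^m\varphi(\xi_j+\mu_j\cdot)\rightharpoonup\phi_j$ in $\dot H^s$. Each $\phi_j$ is orthogonal in $\dot H^s$ to $U$ and to all $Z_a$. Since the scales separate, $\sum\|\phi_j\|^2\le1$. If $\nu_*>p$ is the third eigenvalue, then
\[
\cQ(\varphi)\to1-\sum_jp\int U^{p-1}\phi_j^2\ge1-p/\nu_*>0,
\]
which is a contradiction.

(b) Let $\mathcal K_j=A^{-1}f'(U_j)$. We claim that
\begin{equation}\label{lin}
\|\varphi\|_r\lesssim\Big\|\varphi-\sum_j\mathcal K_j\varphi\Big\|_r
\end{equation}
for all $\varphi\in L^r$ satisfying the orthogonality conditions. By the Hardy--Littlewood--Sobolev inequality,
\begin{equation}\label{hls}
\|A^{-1}(G\varphi)\|_r\lesssim\|G\varphi\|_{r_*}\le\|G\|_{n/2s}\|\varphi\|_r.
\end{equation}
Approximating $U^{p-1}$ in $L^{n/2s}$ by test functions shows that $A^{-1}U^{p-1}$ is compact on $L^r$.

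If \eqref{lin} fails, there is a sequence with all $\lambda_j\to0$, $\|\varphi\|_r=1$ and $\varphi-\sum\mathcal K_j\varphi\to0$ in $L^r$. Fix $j$, and let $\phi$ be a weak limit of $\mu_j^{n/r}\varphi(\xi_j+\mu_j\cdot)$. In these variables the potentials $f'(U_i)$ with $i\ne j$ tend to zero in $L^{r'}_{\rm loc}$, because $r'<n/2s$. Hence $\phi=A^{-1}(pU^{p-1}\phi)$. Since $U^{p-1}\in L^{n/(2s+\theta)}$, we have $U^{p-1}\phi\in L^{(p+1)/p}$, and so $\phi\in\dot H^s$. Thus $\phi$ is a combination of the $Z_a$, and the orthogonality conditions give $\phi=0$. By compactness, $\|\mathcal K_j\varphi\|_r\to0$. This holds for every $j$, contradicting $\|\varphi\|_r=1$.

The remainder in \eqref{dec} belongs to $L^{p+1}\cap L^\infty\subset L^r$. By \eqref{phi}, $\varphi-A^{-1}(V\varphi)=A^{-1}(I-u_t)$. Now (b) follows from \eqref{lin}, \eqref{hls} with $G=V-\sum f'(U_j)$, and the embedding $\dot H^{s+\theta}\subset L^r$.
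\end{proof}

Finally we introduce the normalized scaling mode
\[
\Psi_\mu(x)=\mu^{-2m}Z_{n+1}(x/\mu)=m\alpha_{n,s}\frac{\mu^2-|x|^2}{(\mu^2+|x|^2)^{m+1}}.
\]
It satisfies
\begin{equation}\label{Psi}
|\Psi_\mu|\lesssim(\mu+|x|)^{-2m},\qquad|\nabla\Psi_\mu|\lesssim(\mu+|x|)^{-2m-1},\qquad|\partial_\mu\Psi_\mu|\lesssim\mu(\mu+|x|)^{-2m-2}.
\end{equation}
Integration by parts also gives
\begin{equation}\label{intZ}
\int pU^{p-1}Z_{n+1}=-m\int U^p,\qquad \int U^{p-1}Z_a=0\quad(a\le n).
\end{equation}

\section{The reduced system for the parameters}

In Sections 3--6 we assume $n\ge6s$, and we consider only radial solutions if $(n,s)=(6,1)$. Put $\gamma=m-2s\ge0$, $b_1=0$, and
\[
b_j=\lambda_j^m\mu_j^{-2s}\ \ (j\ge2),\qquad \cD=\|u_t\|_2^2+\sum_{j\ge2}\lambda_j^{2s}b_j,\qquad \cR_j=o(1)b_j+\cD+(\cD b_j)^{1/2}.
\]
Terms containing the factor $b_1$ are understood to vanish. Proposition \ref{pro-lin}(b) with $\theta=s$ and \eqref{A4} give $\|\varphi\|_{2n/(n-4s)}\lesssim\cD^{1/2}$. Then \eqref{phi} gives $\|A\varphi\|_2\lesssim\cD^{1/2}$. By the Hardy inequality $\||x|^{-2s}g\|_2\lesssim\|Ag\|_2$, valid for $n>4s$ \cite{He}, we obtain
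\begin{equation}\label{hardy}
\|\rho^{-2s}\varphi\|_2\lesssim\|A\varphi\|_2\lesssim\cD^{1/2}.
\end{equation}

\begin{lemma}\label{le-mod}
Let $\omega_a=\|Z_a\|_2^{-2}$. For $1\le j\le k$ and $a\le n$,
\begin{align}
\dot\mu_j/\mu_j-\omega_{n+1}\mu_j^{-2s}\ip{\varphi_t}{Z_{j,n+1}}&=\kappa\sigma_jU(\zeta_j)b_j+O(\cR_j),\label{mod1}\\
\dot\xi_{j,a}/\mu_j-\omega_a\mu_j^{-2s}\ip{\varphi_t}{Z_{j,a}}&=O(\cR_j).\label{mod2}
\end{align}
\end{lemma}

\begin{proof}
Multiply \eqref{proj} by $\mu_j^{-2s}$, and write $u_t=\varphi_t+\sum_i\partial_tU_i$. The terms $\varphi_t$ and $\partial_tU_j$ give the left-hand sides, up to the factor $-\omega_a^{-1}$. The term containing $I$ is computed in Lemma \ref{le-I}. We show that all other terms are $O(\cR_j)$.

By Lemma \ref{le-rough} and \eqref{A2}, for $i\ne j$,
\[
\mu_j^{-2s}|\ip{\partial_tU_i}{Z_{j,a}}|\lesssim\cD^{1/2}
\begin{cases}
\mu_j^{-s}(\mu_j/\mu_i)^{m-s}\le b_j^{1/2}&\text{if }i<j,\\
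\mu_i^{-s}(\mu_i/\mu_j)^m\le\cD^{1/2}&\text{if }i>j.
\end{cases}
\]
Here we used $m-s\ge m/2$ and $m\ge2s$.

Since $p\le2$, we have $|f'(v+h)-f'(v)|\lesssim\min\{|v|^{p-2}|h|,|h|^{p-1}\}$, and the right-hand side is subadditive in $|h|$. With $Q_{ij}$ as in Appendix A, this gives
\[
|(V-f'(U_j))\varphi\,Z_{j,a}|\lesssim w_j^{p-1}\varphi^2+|\varphi|\sum_{i\ne j}Q_{ij}.
\]
Since $\mu_j^{-2s}w_j^{p-1}\le\rho^{-4s}$, the first term contributes $O(\cD)$ by \eqref{hardy}. By \eqref{hardy} and \eqref{A2},
\[
\mu_j^{-2s}\int|\varphi|Q_{ij}\lesssim\cD^{1/2}\mu_j^{-2s}\|\rho^{2s}Q_{ij}\|_2\lesssim\cD^{1/2}
\begin{cases}
\mu_j^{-s}(\mu_j/\mu_i)^{m/2}\le b_j^{1/2}&\text{if }i<j,\\
\mu_j^{-s}(\mu_i/\mu_j)^{m/2+s}\le\cD^{1/2}&\text{if }i>j.
\end{cases}
\]
This proves the lemma.
\end{proof}

Next we absorb the terms containing $\varphi_t$ into the parameters.

\begin{lemma}\label{le-cor}
There are continuous functions $\tilde\xi_j$, $\tilde\mu_j$ and $P_j^R$ of $u\in\cV$ with the following properties.
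\begin{itemize}
\item[(a)] $|\tilde\xi_j-\xi_j|=o(1)\mu_j$ and $|\frac d{dt}\tilde\xi_j|\lesssim\mu_j\cR_j$.
\item[(b)] If $n>6s$, then $\tilde\mu_j=(1+o(1))\mu_j$ and
\begin{equation}\label{cor1}
\frac d{dt}\log\tilde\mu_j=\kappa\sigma_jU(\zeta_j)b_j+O(\cR_j).
\end{equation}
\item[(c)] Let $n=6s$, and let either $R=\mu_{j-1}(t)$ or $R$ be a constant with $R\ge\mu_j(t)$. Then $|P_j^R|\lesssim\|\varphi\|(1+\log(R/\mu_j))$ and
\begin{equation}\label{cor2}
\frac d{dt}(\log\mu_j-P_j^R)=\kappa\sigma_jU(\zeta_j)b_j+O(\cR_j+R^{-s}\cD^{1/2}).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
If $n>8s-2d$, then $\langle y\rangle^{2s-2m-d}\in L^2$. Since $\rho\lesssim\mu_j\langle y_j\rangle$, Lemma \ref{le-rough} and \eqref{hardy} then give
\begin{equation}\label{wt}
M_j\mu_j^{-m-2s}\int|\varphi|\langle y_j\rangle^{-2m-d}\,dx\lesssim\cD.
\end{equation}
We may take $d=1$ unless $(n,s)=(6,1)$. In that case $\xi_j\equiv0$, part (a) is trivial, and by \eqref{Psi} only $d=2$ is needed below.

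(a) Put $\tilde\xi_{j,a}=\xi_{j,a}-\omega_a\mu_j^{1-2s}\ip{\varphi}{Z_{j,a}}$. For $a\le n$ we have $|Z_a|\lesssim\langle y\rangle^{-2m-1}\in L^{(p+1)/p}$, which gives the first bound. The second follows from \eqref{mod2}, \eqref{wt} and
\[
|\partial_t(\mu_j^{1-2s}Z_{j,a})|\lesssim M_j\mu_j^{1-m-2s}\langle y_j\rangle^{-2m-1}.
\]

(b) Put $P_j=\omega_{n+1}\mu_j^{-2s}\ip{\varphi}{Z_{j,n+1}}$. Since $Z_{n+1}\in L^{(p+1)/p}$ for $n>6s$, we have $|P_j|\lesssim\|\varphi\|$. Note that $\mu_j^{-2s}Z_{j,n+1}=\iota_j\mu_j^\gamma\Psi_{\mu_j}(x-\xi_j)$. By \eqref{Psi} and \eqref{wt},
\[
\dot P_j=\omega_{n+1}\mu_j^{-2s}\ip{\varphi_t}{Z_{j,n+1}}+\gamma P_j\,\dot\mu_j/\mu_j+O(\cD).
\]
So the left-hand side of \eqref{mod1} equals $(1+\gamma P_j)\dot\mu_j/\mu_j-\dot P_j+O(\cD)$. Dividing by $1+\gamma P_j$, we get \eqref{cor1} with $\tilde\mu_j=\mu_j(1+\gamma P_j)^{-1/\gamma}$.

(c) Now $\gamma=0$, $2m=4s$ and $p=2$. Put
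\[
P_j^R=\omega_{n+1}\iota_j\Big\langle\varphi,\ \chi\Big(\frac{x-\xi_j}R\Big)\Psi_{\mu_j}(x-\xi_j)\Big\rangle.
\]
The bound on $P_j^R$ follows from H\"older's inequality with exponents $3$ and $3/2$. We differentiate $P_j^R$ and compare with \eqref{mod1}. There are three errors.
\begin{itemize}
\item The derivative of $\Psi_{\mu_j}(x-\xi_j)$ contributes $O(\cD)$, by \eqref{wt}.
\item The derivative of the cut-off contributes $O\big((|\dot R|+|\dot\xi_j|)R^{s-1}\|\rho^{-2s}\varphi\|_2\big)$. This is $O(\cD)$ by Lemma \ref{le-rough}, because $s\le1$ and $R\ge\mu_j$.
\item Removing the cut-off from the term containing $\varphi_t$ costs $\|\varphi_t\|_2\|\Psi_{\mu_j}\|_{L^2(|x|>R)}\lesssim R^{-s}\cD^{1/2}$.
\end{itemize}
This proves \eqref{cor2}.
\end{proof}

\section{The Lyapunov functional}

For $2\le j\le k$, define
\[
\ell_j=\begin{cases}\log\tilde\mu_{j-1}-\log\tilde\mu_j&\text{if }n>6s,\\
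\log\mu_{j-1}-\log\mu_j+P_j^{\mu_{j-1}}&\text{if }n=6s,\end{cases}
\qquad q_j=\exp(-s\ell_j/2),\qquad|q|=\sum_jq_j.
\]
By Lemma \ref{le-cor},
\begin{equation}\label{q}
\ell_j=(1+o(1))\log(1/\lambda_j),\qquad\lambda_j^s\le q_j\le\lambda_j^{s/4}.
\end{equation}
If $n=6s$, then $b_j=\mu_{j-1}^{-2s}$, so Lemma \ref{le-rough} gives $|\dot\mu_{j-1}|/\mu_{j-1}\lesssim(\cD b_j)^{1/2}$. In both cases we obtain
\begin{equation}\label{ell}
\dot\ell_j=-\kappa\sigma_jU(\zeta_j)b_j+O(\cR_j)+O(b_{j-1}),
\end{equation}
and the last term is absent if $n=6s$. We set
\[
\cD_1=\|u_t\|_2^2+\sum_{j\ge2}q_jb_j\ge\cD,\qquad \cF=J(u)-kJ(U)-\sum_{j\ge2}\vartheta^j\sigma_jq_j.
\]
The function $\cF$ is continuous on $\cV$.

\begin{proposition}\label{pro-F}
For a suitable constant $\vartheta>0$, independent of $\delta$, we have
\begin{gather}
-\dot\cF\approx\cD_1>0,\qquad|\dot q_j|+\Big|\frac d{dt}e_j^2\Big|\lesssim\cD_1,\qquad e_j^2\lesssim\mu_j^{2s}\cD,\label{F1}\\
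\cF=\frac12\cQ(\varphi)-\sum_{j\ge2}\vartheta^j\sigma_jq_j+o(1)(\|\varphi\|^2+|q|).\label{F2}
\end{gather}
Consequently,
\begin{equation}\label{F3}
|\cF|\lesssim\|\varphi\|^2+|q|,\qquad c\|\varphi\|^2\le\cF+C(|e|^2+|q|),
\end{equation}
and $\cF\ge-C|e|^2$ if all $\sigma_j=-1$.
\end{proposition}

\begin{proof}
We first claim that, for $j\ge3$,
\begin{equation}\label{cross}
q_jb_{j-1}\le q_{j-1}b_{j-1}+o(1)q_jb_j.
\end{equation}
This is clear if $q_j\le q_{j-1}$. Otherwise $\ell_j<\ell_{j-1}$, so $\lambda_{j-1}\le\lambda_j^{1-o(1)}$ by \eqref{q}. Then
\[
b_{j-1}/b_j=(\lambda_{j-1}/\lambda_j)^m\lambda_j^{2s}\le\lambda_j^s,
\]
and \eqref{cross} follows.

Since $|\zeta_j|<K$, we have $U(\zeta_j)\approx1$. We apply Young's inequality to $(\cD b_j)^{1/2}$ in \eqref{ell} and then use \eqref{cross}. This gives $|\dot q_j|\lesssim\cD_1$ and
\[
\sigma_j\dot q_j\ge c\,q_jb_j-Cq_{j-1}b_{j-1}-o(1)\cD,
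\]
where the middle term is absent for $j=2$. Choose $\vartheta$ with $C\vartheta\le c/2$. Then
\[
\sum_j\vartheta^j\sigma_j\dot q_j\ge\frac c2\sum_j\vartheta^jq_jb_j-o(1)\cD.
\]
Adding the energy identity gives $-\dot\cF\approx\cD_1$.

Next, \eqref{hardy} gives $|e_j|\lesssim\cD^{1/2}\|\rho^{2s}w_j^p\|_2\lesssim\mu_j^s\cD^{1/2}$. Lemma \ref{le-rough} gives
\[
|\dot e_j|\lesssim\mu_j^{-s}\|\varphi_t\|_2+M_j\|\varphi\|\lesssim\mu_j^{-s}\cD^{1/2}.
\]
This proves \eqref{F1}.

Finally, Taylor's formula and \eqref{A3} give
\[
J(u)=J(\bar U)-\ip I\varphi+\tfrac12\cQ(\varphi)+o(1)\|\varphi\|^2.
\]
Since $\lambda_j^m=o(1)q_j$, \eqref{F2} follows from \eqref{A4}. The remaining claims follow from \eqref{F2} and Proposition \ref{pro-lin}(a).
\end{proof}

In particular, on any time interval where $u(t)\in\cV$,
\begin{equation}\label{small}
\int\cD_1\,dt\lesssim\sup_{\cV}|\cF|\lesssim\delta^{s/4}.
\end{equation}

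\begin{lemma}\label{le-nc}
Let $u(t)\in\cV$ for all $t$ in an interval $\mathcal I$, and let $t_0\in\mathcal I$.
\begin{itemize}
\item[(a)] For $t\in\mathcal I$,
\[
\Big|\log\frac{\mu_1(t)}{\mu_1(t_0)}\Big|\le1+\frac1{4s}\log\Big(1+\frac{|t-t_0|}{\mu_1(t_0)^{2s}}\Big).
\]
\item[(b)] If $|\mathcal I|\le T$ and $|\log\mu_j(t_0)|\le\Lambda$ for all $j$, then $|\log\mu_j|\le C(T,\Lambda)$ on $\mathcal I$ for all $j$.
\item[(c)] If $\mathcal I=[0,T)$ with $T<\infty$, then $u$ extends as a solution beyond $T$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $n>6s$, this follows from \eqref{cor1} and \eqref{small}, because $\cR_1=\cD$. Let $n=6s$, and rescale so that $\mu_1(t_0)=1$. By Lemma \ref{le-rough} and \eqref{small}, we have $\mu_1\le R$ between $t_0$ and $t$, where $R^s=1+|t-t_0|^{1/2}$. Integrating \eqref{cor2} with this $R$, we get
\[
|\log\mu_1(t)|\lesssim\delta^{s/8}\big(1+\log R+|\log\mu_1(t)|\big).
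\]
This implies (a) for small $\delta$.

(b) We have $b_j=\lambda_j^\gamma\mu_{j-1}^{-2s}\le\mu_{j-1}^{-2s}$. Hence $|\dot\ell_j|\lesssim\mu_{j-1}^{-2s}+\cD$ by \eqref{ell}. The claim follows by induction on $j$ from (a), \eqref{q} and \eqref{small}.

(c) By (b), $|u|\le B+|\varphi|$ on $[0,T)$ for some constant $B$. By Lemma \ref{le-B}, $u$ is bounded in $L^\infty$. It is also bounded in $\dot H^s$, so it extends.
\end{proof}

\section{The asymptotic behavior}

In this section $u(t)\in\cV$ for all $t\ge0$ or for all $t\le0$. We write $t=\varsigma\tau$, with $\varsigma\in\{\pm1\}$ and $\tau\ge0$, and we regard all quantities as functions of $\tau$. Constants may now depend on $u$. By \eqref{small} and Lemma \ref{le-nc},
\begin{equation}\label{basic}
\int_0^\infty\cD_1\,d\tau<\infty,\qquad(1+\tau)^{-1/2}\lesssim\mu_1^{2s}\lesssim(1+\tau)^{1/2}.
\end{equation}

\begin{proposition}\label{pro-conv}
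We have $\|\varphi\|+\sum\lambda_j\to0$ and $\cF\to0$ as $\tau\to\infty$. In particular, $u$ is a $k$-tower.
\end{proposition}

\begin{proof}
By \eqref{F1}, both $q_j$ and $e_j^2$ converge. If one of the limits were positive, then $\cD_1\gtrsim\mu_1^{-2s}$ for large $\tau$, contradicting \eqref{basic}. So $q_j\to0$, $\lambda_j\to0$ and $e\to0$.

Choose $\tau_l\to\infty$ with $\tau_l\cD(\tau_l)\to0$. Let $\Pi_l$ be the Fourier projection onto frequencies at most $\tau_l^{-1/2s}$. By \eqref{hardy},
\[
\|(1-\Pi_l)\varphi(\tau_l)\|\le\tau_l^{1/2}\|A\varphi(\tau_l)\|_2\to0.
\]
For fixed $\tau_*$, Lemma \ref{le-rough} gives
\[
\|\Pi_l\varphi(\tau_l)\|\le\|\Pi_l\varphi(\tau_*)\|+\tau_l^{-1/2}\int_{\tau_*}^{\tau_l}\|\varphi_t\|_2\le\|\Pi_l\varphi(\tau_*)\|+C\Big(\int_{\tau_*}^\infty\cD\Big)^{1/2}.
\]
Letting $l\to\infty$ and then $\tau_*\to\infty$, we get $\|\varphi(\tau_l)\|\to0$. Since $\cF$ is monotone, \eqref{F3} gives first $\cF\to0$ and then $\|\varphi\|\to0$.
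\end{proof}

\begin{lemma}\label{le-L}
If $n=6s$ and $\varsigma=1$, assume $u(0)\in L^2$. Then $\mu_1$ converges to some $L\in(0,\infty)$.
\end{lemma}

\begin{proof}
If $n>6s$, this follows from \eqref{cor1}. Let $n=6s$, and put $X(\tau)=\int_\tau^\infty\cD_1$. By Propositions \ref{pro-F} and \ref{pro-conv}, we have $\varsigma\cF\approx X$ and $|e|^2+|q|+\|\varphi\|^2\lesssim X$. Since $b_j\ge\mu_1^{-2s}$, we also have
\begin{equation}\label{eqD}
|e|^2+|q|\lesssim\mu_1^{2s}\cD_1\lesssim(1+\tau)^{1/2}\cD_1.
\end{equation}
We claim that $X\lesssim\tau^{-1/4}$.

If $\varsigma=-1$, then \eqref{F3} and \eqref{eqD} give
\[
X\lesssim-\cF\lesssim|e|^2+|q|\lesssim-(1+\tau)^{1/2}X'.
\]
Hence $X\lesssim\exp(-c\sqrt\tau)$.

If $\varsigma=1$, then $\varphi(t)\in L^2$. We pair \eqref{phi} with $\varphi$, and use Proposition \ref{pro-lin}(a) and \eqref{A4}:
\[
\frac12\frac d{dt}\|\varphi\|_2^2+c\|\varphi\|^2\lesssim|e|^2+|q|+\|\partial_t\bar U\|_{12/7}\|\varphi\|_{12/5}.
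\]
Lemma \ref{le-rough} gives $\|\partial_t\bar U\|_{12/7}\lesssim\mu_1^{s/2}\cD^{1/2}$. Since $p+1=3$, interpolation gives $\|\varphi\|_{12/5}\lesssim\|\varphi\|_2^{1/2}\|\varphi\|^{1/2}$. So the last product is at most
\[
\epsilon\|\varphi\|^2+C_\epsilon\,\mu_1^{2s/3}\cD^{2/3}\|\varphi\|_2^{2/3}.
\]
Let $Y(\tau)=\sup_{[0,\tau]}\|\varphi\|_2^2+\int_0^\tau\|\varphi\|^2$. By \eqref{basic} and \eqref{eqD}, for $\tau\ge1$,
\[
Y\lesssim\tau^{1/2}+\tau^{1/6}\tau^{1/3}Y^{1/3},\qquad\text{so that}\qquad Y\lesssim\tau^{3/4}.
\]
Since $X$ is decreasing and $X\lesssim\|\varphi\|^2+|q|$, we get $\tau X(\tau)\lesssim Y(\tau)+\int_0^\tau|q|\lesssim\tau^{3/4}$. The claim is proved.

For large $\tau$, we integrate \eqref{cor2} with $j=1$ and $R=\tau^{1/2s}$ over subintervals of $[\tau,2\tau]$. The oscillation of $\log\mu_1$ on $[\tau,2\tau]$ is at most $CX(\tau)^{1/2}\log\tau\lesssim\tau^{-1/8}\log\tau$. This is summable over dyadic $\tau$, which proves the lemma.
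\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Lemma \ref{le-dec} and a translation in time, we may assume that we are in the setting of this section, and we may use the parameters of \eqref{dec}. Now $o(1)\to0$ as $\tau\to\infty$. We write $h$ for any function in $L^1(0,\infty)$. Choose $\epsilon(\tau)\to0$ so slowly that $\cD/\epsilon\in L^1$. Since $(\cD b_j)^{1/2}\le\epsilon b_j+\cD/\epsilon$, we have $\cR_j\le o(1)b_j+h$. Thus, for $j\ge2$,
\begin{equation}\label{ode}
\varsigma\sigma_j\kappa U(\zeta_j)(1+o(1))b_j+h=\begin{cases}\partial_\tau\log\tilde\mu_j&\text{if }n>6s,\\-\partial_\tau\ell_j&\text{if }n=6s.\end{cases}
\end{equation}

(i) By Proposition \ref{pro-conv} and Lemma \ref{le-L}, we have $\log\tilde\mu_j\to-\infty$ in the first case and $-\ell_j\to-\infty$ in the second. By \eqref{ode}, this forces $\varsigma\sigma_j=-1$, which is the claim on the signs.

In the backward case, suppose that $\iota_1=1$. Then $v=\max\{-u,0\}\le|\varphi|$. Lemma \ref{le-B} with $B=0$ and $t_0\to-\infty$ gives $v=0$. Duhamel's formula then gives $u>0$.

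(ii) We have $\mu_1\cR_1\lesssim\cD$. For $j\ge2$ we have $\mu_j\cR_j\lesssim\lambda_jb_j+\cD\lesssim\cD_1$, because $\lambda_j\le q_j$. By Lemma \ref{le-cor}(a), every $\xi_j$ converges. For $j\ge3$ we have $|\xi_j-\xi_{j-1}|\le K\mu_{j-1}\to0$, so the limits of $\xi_2,\dots,\xi_k$ coincide. In particular $\kappa U(\zeta_2)\to c_2$.

(iii) Let $j\ge2$. By \eqref{ode}, the function $\hat\mu_j=\tilde\mu_j\exp(\int_\tau^\infty h)=(1+o(1))\mu_j$ satisfies $\partial_\tau\hat\mu_j\le-c\,b_j\hat\mu_j$ for large $\tau$. Hence $\hat\mu_j$ decreases, and $\int_\tau^\infty\hat\mu_jb_j\lesssim\hat\mu_j(\tau)$. Lemma \ref{le-cor}(a) now gives
\[
|\xi_j(\tau)-\xi^*|\lesssim o(\mu_j(\tau))+\int_\tau^\infty\hat\mu_j\big(o(1)b_j+|h|\big)=o(\mu_j(\tau)).
\]
Therefore $\zeta_j\to0$ for $j\ge3$. Since $b_j=\mu_j^\gamma\mu_{j-1}^{-m}$, equation \eqref{ode} becomes
\[
\partial_\tau\hat\mu_j^{-\gamma}=\gamma(c_j+o(1))\mu_{j-1}^{-m}.
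\]
The exponents \eqref{alpha} satisfy $\alpha_1=0$ and $\gamma\alpha_j=1+m\alpha_{j-1}$. If $\mu_{j-1}=(1+o(1))\beta_{j-1}\tau^{-\alpha_{j-1}}$, then integration gives
\[
\mu_j^{-\gamma}=(1+o(1))\frac{c_j}{\alpha_j}\beta_{j-1}^{-m}\tau^{\gamma\alpha_j}.
\]
So (iii) follows by induction on $j$.

(iv) Here $b_j=\mu_{j-1}^{-2s}\gtrsim1$, and $b_{j-1}=o(b_j)$. Integrating \eqref{ode}, and using $\log(1/\mu_j)=\sum_{i=2}^j\log(1/\lambda_i)+O(1)$, we get
\[
\log\mu_j^{-2s}=(1+o(1))\,2s\kappa\int_0^\tau U(\zeta_j)\mu_{j-1}^{-2s}.
\]
For $j=2$ this is (iv). For $j\ge3$ it shows that $\log\mu_j^{-2s}$ lies between $c\inf_{[\tau-1,\tau]}\mu_{j-1}^{-2s}$ and $C\tau\sup_{[0,\tau]}\mu_{j-1}^{-2s}$. Taking $j-2$ further logarithms, we obtain (iv) by induction.

(v) By Lemma \ref{le-rough}, $|\partial_t\mu_k^s|\lesssim\|u_t\|_2$. So $\mu_k$ changes by a factor $1+o(1)$ on the time interval $[t-\mu_k(t)^{2s},t]$. Rescale so that $\mu_k(t)=1$. By Lemma \ref{le-B}, $u$ is uniformly bounded on $[t-\frac12,t]$. By Duhamel's formula, $u(t)$ is then uniformly H\"older continuous, and hence so is $\varphi(t)$. Since $\|\varphi(t)\|_{p+1}\to0$, it follows that $\|\varphi(t)\|_\infty\to0$ in the rescaled variables. This is (v).
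\end{proof}

\section{The topological problem}

In this section all functions are radial. Put $d(u)=\|\varphi\|^2+|q|$.

\begin{lemma}\label{le-trap}
There is $\eta_0>0$ with the following property. Let $u(0)\in\cV\cap L^\infty$ with $d(u(0))\le\eta_0$, and let $0<\eta\le\eta_0$. As long as $\cF(u(t))\ge-\eta$, the solution exists and lies in $\cV$, with
\begin{equation}\label{half}
\|\varphi\|\le\delta/2,\qquad\lambda_j\le\delta/2.
\end{equation}
The exit time $T_\eta=\inf\{t\ge0:\cF(u(t))\le-\eta\}\in[0,\infty]$ depends continuously on $u(0)$ in $\dot H^s\cap L^\infty$.
\end{lemma}

\begin{proof}
Suppose that $u\in\cV$ on $[0,t]$ and $\cF(u(t))\ge-\eta$. By \eqref{F1} and \eqref{F3}, $\int_0^t\cD_1\lesssim\eta_0$. Hence $|e|^2+|q|\lesssim\eta_0$ at time $t$, and then $\|\varphi\|^2\lesssim\eta_0$. This gives \eqref{half} for small $\eta_0$.

By Lemma \ref{le-nc}, the solution does not cease to exist in finite time, and its parameters stay in a compact set on bounded intervals. Together with \eqref{half}, this shows that it cannot leave the open set $\cV$. The continuity of $T_\eta$ follows from continuous dependence on the data, because $\cF$ is strictly decreasing.
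\end{proof}

We now choose the initial data. Fix the signs, and take $\xi_j=0$, $\mu_1=1$ and small ratios $\lambda=(\lambda_2,\dots,\lambda_k)$. By \eqref{A1}, the Gram matrix in $\dot H^s$ of the $2k$ functions $U_j,Z_{j,n+1}$ is a fixed positive diagonal matrix up to $o(1)$. So for $z\in\R^k$ there is a unique $\varphi_z$ in their span such that
\[
\ip{\varphi_z}{AZ_{j,n+1}}=0,\qquad\ip{\varphi_z}{AU_j}=z_j\qquad(1\le j\le k).
\]
In $\dot H^s$ we have $\varphi_z=\|U\|^{-2}\sum z_jU_j+o(1)|z|$. Hence $\cQ(\varphi_z)=(1-p+o(1))\|U\|^{-2}|z|^2$.

Put $u_{z,\lambda}=\bar U+\varphi_z$, which depends continuously on $(z,\lambda)$ in $H^s\cap L^\infty$. Fix $\varepsilon,\bar\lambda>0$ so small that $u_{z,\lambda}\in\cV$ and $d(u_{z,\lambda})\le\eta_0$ whenever $|z|\le\varepsilon$ and $0<\lambda_j\le\bar\lambda$. By \eqref{F2},
\begin{equation}\label{F0}
\cF(u_{z,\lambda})\le-c|z|^2-\sum_j\vartheta^j\sigma_jq_j+o(1)|q|.
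\end{equation}

\begin{proof}[Proof of Theorem \ref{th1}(a)]
\emph{The forward tower.} Take $\iota_j=(-1)^{j-1}$. By \eqref{F0}, we can fix small $\lambda$ and $\eta$ such that $\cF(u_{z,\lambda})\le-\eta$ when $|z|=\varepsilon$. For these $z$ we have $T_\eta=0$.

Suppose that $T_\eta<\infty$ for all $|z|\le\varepsilon$. Then the map $z\mapsto e(u(T_\eta))$ is continuous on the closed ball and equals the identity on its boundary. It does not vanish, because $-C|e|^2\le\cF\le-\eta$ at the exit time. This contradicts Brouwer's theorem.

So $T_\eta=\infty$ for some $z$. By Lemma \ref{le-trap} and Proposition \ref{pro-conv}, the corresponding solution is a forward $k$-tower. By Lemma \ref{le-L} and a rescaling, we may arrange that $\mu_1\to1$.

\smallskip
\emph{The backward tower.} Take all $\iota_j=1$. By \eqref{F0} and \eqref{q}, there is $\eta\in(0,\eta_0]$ such that $\cF(u_{z,\lambda})\le-\eta$ whenever $|z|=\varepsilon$ or some $\lambda_j=\bar\lambda$. By \eqref{F3} and \eqref{q}, we can fix $\lambda_*\in(0,\bar\lambda)$ such that $\cF(u)>-\eta$ for every $u\in\cV$ with
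\[
(e,\lambda)(u)=\mathbf p:=(0;\lambda_*,\dots,\lambda_*).
\]

Let $T>0$. By Lemma \ref{le-nc}(a) and (b), there is $\underline\lambda\in(0,\lambda_*)$, depending on $T$, with the following property. If a solution with $\mu_1(0)=1$ stays in $\cV$ on $[0,t]$ for some $t\le T$, and if all $\lambda_j(t)=\lambda_*$, then all $\lambda_j(0)>\underline\lambda$. On the closure of $\Omega=\{|z|<\varepsilon\}\times(\underline\lambda,\bar\lambda)^{k-1}$, consider the continuous homotopy
\[
H_t(z,\lambda)=(e,\lambda)\big(u(\min\{t,T_\eta\})\big),\qquad0\le t\le T,
\]
where $u$ is the solution with data $u_{z,\lambda}$. The map $H_0$ is the identity, and $\mathbf p\in\Omega$.

We check that $\mathbf p\notin H_t(\partial\Omega)$. On the faces $|z|=\varepsilon$ and $\lambda_j=\bar\lambda$ we have $T_\eta=0$, so $H_t$ is the identity there. On the faces $\lambda_j=\underline\lambda$, the value $\mathbf p$ is excluded by the choice of $\underline\lambda$. By the homotopy invariance of the degree, $H_T(z,\lambda)=\mathbf p$ for some $(z,\lambda)\in\Omega$. The choice of $\lambda_*$ then forces $T_\eta>T$.

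Translate this solution in time and rescale it so that the final time is $0$ and $\mu_1(0)=1$. We obtain a solution $u^T$ on $[-S_T,0]$ which satisfies \eqref{half}, and for which $\mu_j(0)=\lambda_*^{j-1}$. By Lemma \ref{le-nc}(a), $S_T\gtrsim T(1+T)^{-1/2}\to\infty$.

On each interval $[-S,0]$, the following bounds hold uniformly for large $T$. The functions $\log\mu_j$ are bounded by Lemma \ref{le-nc}(b), and equicontinuous by Lemma \ref{le-rough}. The solutions $u^T$ are bounded in $\dot H^s$, and also in $L^\infty$ by Lemma \ref{le-B}. The derivatives $u^T_t$ are bounded in $L^2_tL^2_x$ by \eqref{small}.

Along a sequence $T\to\infty$, the scales therefore converge locally uniformly. Also $u^T\to u$ in $C_{\rm loc}((-\infty,0];L^2_{\rm loc})$, and weakly in $\dot H^s$ at each time. Duhamel's formula passes to the limit by dominated convergence. Since $f(u)$ is locally bounded in time with values in $L^2$, the limit belongs to $C_t\dot H^s$, so it is a solution on $(-\infty,0]$.

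The orthogonality conditions and \eqref{half} also pass to the limit. Hence $u(t)\in\cV$ for all $t\le0$, and $u$ is a backward $k$-tower by Proposition \ref{pro-conv}. By Theorem \ref{th2}, it is positive and $\mu_1$ has a positive limit, which we normalize to $1$.
\end{proof}

\section{The case $n<6s$}

\begin{proof}[Proof of Theorem \ref{th1}(b)]
Now $m<2s$ and $p>2$. Suppose that $u$ is a $k$-tower. We may assume $\iota_k=1$, and we use the decomposition \eqref{dec}.

Fix $T>0$ and a sequence $t_l\to\pm\infty$. Translate and rescale $u$ so that $t_l$ becomes $0$, with $\mu_{k-1}(0)=1$ and $\xi_{k-1}(0)=0$. Let $\mathcal I=[0,T]$ in the forward case and $\mathcal I=[-T,0]$ in the backward case. In this proof $o(1)$ refers to $l\to\infty$ with $T$ fixed, uniformly on $\mathcal I$, and implicit constants do not depend on $T$. Since $J(u(t))\to kJ(U)$,
\begin{equation}\label{win}
\int_{\mathcal I}\|u_t\|_2^2\,dt=o(1),\qquad\|\varphi\|+\sum_j\lambda_j=o(1).
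\end{equation}

For large $l$, we have $|\log\mu_{k-1}|+|\xi_{k-1}|\le1$ on $\mathcal I$. Indeed, suppose that equality holds at some time $t_l'\in\mathcal I$ along a subsequence. Then $u(0)$ and $u(t_l')$ have different bubbles as weak limits, whereas $\|u(t_l')-u(0)\|_2\to0$ by \eqref{win}.

Write $\mu=\mu_k=o(1)$ and $H=\sum_{i<k}U_i$. We take
\[
\theta=\frac{2s}p,\qquad\text{so that}\qquad m-\theta=\frac mp,\qquad r=p(p+1),\qquad\frac m2<\theta<\min\{m,s\}.
\]
Then $\|H\|_{p+1}+\|H\|_r+\|H\|_\infty\lesssim1$.

\smallskip
\noindent(1) \textbf{Estimate of $\varphi$.} By \eqref{phi} and \eqref{A4}, we have $\|I\|_{(p+1)/p}+\|u_t\|_{\dot H^{-s}}=o(1)$. Interpolation gives
\[
\|u_t\|_{\dot H^{\theta-s}}\le o(1)\|u_t\|_2^{2/p}.
\]
Next, $|I|\lesssim w_k^{p-1}+1$, and hence $|I|\lesssim w_k^{p-1}+\min\{|I|,1\}$. Since $n/r_*=2s+m/p<4s$, we have $\|w_k^{p-1}\|_{r_*}\lesssim\mu^{m/p}$. Since also $r_*>(p+1)/p$, we get $\|I\|_{r_*}=o(1)$. Proposition \ref{pro-lin}(b) now gives
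\begin{equation}\label{phir}
\int_{\mathcal I}\|\varphi\|_r^p\,dt=o(1).
\end{equation}

\smallskip
\noindent(2) \textbf{The projected equation.} We use two consequences of H\"older's inequality:
\begin{equation}\label{two}
\mu^{-m}\int w_k^{p-1}v^2\lesssim\mu^{2\theta-m}\|v\|_r^2,\qquad\mu^{-m}\int w_k|F|\lesssim\|F\|_{p+1}+\|F\|_{(p+1)/p}.
\end{equation}
The first holds because $n(1-2/r)=2s+2\theta<4s$. The second holds because $\mu^{-m}w_k\le\rho^{-2m}$, which belongs to $L^{(p+1)/p}(\rho<1)$ since $p>2$, and to $L^{p+1}(\rho>1)$.

Since $p>2$,
\[
|(V-f'(U_k))\varphi|\lesssim w_k^{p-2}(|H||\varphi|+\varphi^2)+|H|^{p-1}|\varphi|+|\varphi|^p.
\]
By \eqref{two} and the Cauchy--Schwarz inequality, the last term of \eqref{proj}, multiplied by $\mu^{-m}$, is $O(\|\varphi\|_r+\|\varphi\|_r^p)+o(1)$. Similarly,
\[
|I-f'(U_k)H|\lesssim w_k^{p-2}H^2+F,\qquad F:=\min\{w_k,|H|\}|H|^{p-1}+\Big|f(H)-\sum_{i<k}f(U_i)\Big|.
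\]
The function $F$ is bounded, and $F\lesssim\sum_{i<j}Q_{ij}$. So $\|F\|_{(p+1)/p}+\|F\|_{p+1}=o(1)$ by \eqref{A1}. As $2\theta>m$, it follows from \eqref{two} that $\mu^{-m}\ip{I-f'(U_k)H}{Z_{k,n+1}}=o(1)$. Finally, dominated convergence and \eqref{intZ} give
\[
\mu^{-m}\ip{f'(U_k)H}{Z_{k,n+1}}=-m\,\iota_{k-1}\mu_{k-1}^{-m}U(\zeta_k)\int U^p+o(1).
\]
This has a fixed sign and is bounded away from zero. Note that $\mu^{-m}Z_{k,n+1}=\Psi_\mu(x-\xi_k)$. Using \eqref{phir}, we conclude that
\begin{equation}\label{lower}
\Big|\int_{\mathcal I}\ip{u_t}{\Psi_\mu(\cdot-\xi_k)}\,dt\Big|\ge cT-o(1).
\end{equation}

\smallskip
\noindent(3) \textbf{Integration by parts in time.} For $\mu\le1$, the dyadic piece of $(1-\chi)\Psi_\mu$ located at $|x|\approx2^i$ has $\dot H^s$ norm $O(2^{-mi})$. Hence $\|(1-\chi)\Psi_\mu\|\lesssim1$. Since $\|u_t\|_{\dot H^{-s}}=o(1)$, we may replace the test function in \eqref{lower} by $\psi=(\chi\Psi_\mu)(\cdot-\xi_k)$. Now
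\[
\int_{\mathcal I}\ip{u_t}\psi\,dt=\ip u\psi\Big|_{\partial\mathcal I}-\int_{\mathcal I}\ip{H+\varphi}{\psi_t}\,dt-\int_{\mathcal I}\ip{U_k}{\psi_t}\,dt.
\]
The boundary terms are $O(1)$, because $\|\psi\|_{(p+1)/p}\lesssim1$.

By \eqref{Psi}, Lemma \ref{le-rough} and $s\le1$,
\[
|\psi_t|\lesssim M_k\,\mu\,(\mu+\rho)^{-2m-1}1_{\{\rho\le2\}}\lesssim\|u_t\|_2\,\rho^{-2m-s}1_{\{\rho\le2\}}.
\]
Since $m<s+\theta$, we have $2m+s<n/r'$, so $\|\psi_t\|_{r'}\lesssim\|u_t\|_2$. By \eqref{win} and \eqref{phir}, the second term is $o(1)$.

In the third term, the contribution of $\dot\xi_k$ vanishes by parity. Thus $\ip{U_k}{\psi_t}=\dot\mu\,G(\mu)$, where $G(\mu)=\int U_{\mu,0}\,\chi\,\partial_\mu\Psi_\mu$. By \eqref{Psi} and $4m+2>n$, we have $|G(\mu)|\lesssim\mu^{2s-m-1}$. This is integrable at $\mu=0$, because $m<2s$. So the third term is $o(1)$.

Comparing with \eqref{lower} and letting $l\to\infty$, we obtain $cT\le C$, with $c$ and $C$ independent of $T$. This is false for large $T$.
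\end{proof}

\appendix
\section{Some estimates for the interaction}

With $w_j$ as in \eqref{w}, put $Q_{il}=\max\{w_i,w_l\}^{p-1}\min\{w_i,w_l\}$. If $p\le2$, then $Q_{il}=\min\{w_i^{p-1}w_l,\,w_l^{p-1}w_i\}$. We repeatedly use $w_j\le\min\{\mu_j^{-m},\mu_j^m\rho^{-2m}\}$.

\begin{lemma}
Let $i<l$ and $\lambda=\mu_l/\mu_i$. Then
\begin{equation}\label{A1}
\int(w_i^pw_l+w_l^pw_i)+\|Q_{il}\|_{(p+1)/p}^2\lesssim\lambda^m.
\end{equation}
If $n\ge6s$, then also
\begin{equation}\label{A2}
\int w_iw_l\lesssim\mu_i^{2s}\lambda^m,\qquad\mu_l^{2s}\|Q_{il}\|_2^2+\mu_i^{-2s}\|\rho^{2s}Q_{il}\|_2^2\lesssim\lambda^{m+2s}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\int w_l^pw_i\le\mu_i^{-m}\int w_l^p\lesssim\lambda^m$ and $\int w_i^pw_l\le\mu_l^m\int w_i^p\rho^{-2m}\lesssim\lambda^m$. Moreover $Q_{il}^{(p+1)/p}\le w_i^pw_l+w_l^pw_i$, and $2p/(p+1)\ge1$. This proves \eqref{A1}.

Let $n\ge6s$. The first bound in \eqref{A2} follows from $w_l\le\mu_l^m\rho^{-2m}$ and $2m<n<4m$. Put $\bar\mu=\sqrt{\mu_i\mu_l}$. On $\{\rho\le\bar\mu\}$ we use $Q_{il}\le\mu_i^{-m}w_l^{p-1}$, which gives
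\begin{align*}
\mu_l^{2s}\int_{\rho\le\bar\mu}Q_{il}^2&\lesssim\lambda^{2m}\int_{|y|\le\lambda^{-1/2}}\langle y\rangle^{-8s}\,dy\lesssim\lambda^{2m-\frac{n-6s}2}=\lambda^{m+2s},\\
\mu_i^{-2s}\int_{\rho\le\bar\mu}\rho^{4s}Q_{il}^2&\lesssim\mu_i^{-2s-2m}\mu_l^{4s}\bar\mu^{n-4s}=\lambda^{m+3s}.
\end{align*}
On $\{\rho>\bar\mu\}$ we use $Q_{il}\le w_i^{p-1}\mu_l^m\rho^{-2m}$, which gives
\begin{align*}
\mu_l^{2s}\int_{\rho>\bar\mu}Q_{il}^2&\lesssim\mu_l^{2s+2m}\mu_i^{-4s}\bar\mu^{n-4m}=\lambda^{m+3s},\\
\mu_i^{-2s}\int_{\rho>\bar\mu}\rho^{4s}Q_{il}^2&\lesssim\lambda^{2m}\int_{|y|>\lambda^{1/2}}|y|^{4s-4m}\langle y\rangle^{-8s}\,dy\lesssim\lambda^{m+2s}.
\end{align*}
In the last step we used $|y|^{4s-2m}\le\lambda^{2s-m}$ on the region of integration, and $|y|^{-2m}\langle y\rangle^{-8s}\in L^1$.
\end{proof}

Expanding at each point around the largest $|U_j|$, we obtain $|I|\lesssim\sum_{i<l}Q_{il}$ and
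\[
\Big|f'(\bar U)-\sum_jf'(U_j)\Big|^{\frac n{2s}}+\Big||\bar U|^{p+1}-\sum_j|U_j|^{p+1}\Big|\lesssim\sum_{i\ne l}w_i^pw_l.
\]
The map $f':L^{p+1}\to L^{n/2s}$ is uniformly continuous on bounded sets. Therefore
\begin{gather}
\sup_{0\le\omega\le1}\Big\|f'(\bar U+\omega\varphi)-\sum_jf'(U_j)\Big\|_{n/2s}=o(1),\label{A3}\\
|J(\bar U)-kJ(U)|+\|I\|_{(p+1)/p}^2\lesssim\sum_j\lambda_j^m,\qquad\|I\|_2^2\lesssim\sum_j\lambda_j^{2s}b_j,\label{A4}
\end{gather}
where the last bound is for $n\ge6s$.

\begin{lemma}\label{le-I}
If $n\ge6s$, then
\[
\mu_j^{-2s}\ip I{Z_{j,a}}=-\delta_{a,n+1}\,m\,\sigma_jU(\zeta_j)b_j\int U^p+o(1)b_j+O\Big(\sum_l\lambda_l^{2s}b_l\Big).
\]
\end{lemma}

\begin{proof}
Let $H=\sum_{i<j}U_i$, and write $I=I_1+I_2+I_3$, where
\begin{gather*}
I_1=f(U_j+H)-f(U_j)-f(H),\qquad I_2=f(H)-\sum_{i<j}f(U_i),\\
I_3=f(\bar U)-f(U_j+H)-\sum_{l>j}f(U_l).
\end{gather*}
For $p\le2$ we have $|f(v+h)-f(v)-f(h)|\lesssim|v|^{p-1}|h|$ for all real $v,h$. Adding the bubbles one at a time, we find
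\[
|I_1|\lesssim\mu_{j-1}^{-m}w_j^{p-1},\qquad|I_2|\lesssim\sum_{i<l<j}\mu_i^{-m}w_l^{p-1},\qquad|I_3|\lesssim\sum_{l>j}\sum_{i<l}w_i^{p-1}w_l.
\]
Since $w_i^{p-1}w_j\le w_i^p+w_j^p$, the bound \eqref{A1} gives
\[
\mu_j^{-2s}\int|I_3|w_j\lesssim\mu_j^{-2s}\sum_{l>j}\lambda_l^m\le\sum_{l>j}\lambda_l^{2s}b_l.
\]
Since $\int w_l^{p-1}\rho^{-2m}\lesssim1$, we have $\mu_j^{-2s}\int|I_2|w_j\lesssim\lambda_{j-1}^mb_j$ for $j\ge3$, while $I_2=0$ for $j\le2$.

Finally, $I_1=0$ if $j=1$. If $j\ge2$, then in the variable $y=y_j$,
\[
\lambda_j^{-m}\mu_j^{mp}I_1=\iota_{j-1}U(\zeta_j)\,pU(y)^{p-1}+o(1)
\]
locally uniformly, and the left-hand side is bounded by $CU(y)^{p-1}$. Dominated convergence and \eqref{intZ} complete the proof.
\end{proof}

\section{Some estimates for the fractional heat equation}

The kernel of $e^{-tA}$ is positive and has mass one. Moreover,
\[
\|e^{-tA}g\|_\infty\lesssim t^{-\frac n{2sr}}\|g\|_r,\qquad\|\nabla e^{-tA}g\|_\infty\lesssim t^{-\frac1{2s}}\|g\|_\infty.
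\]
The map $f$ is locally Lipschitz from $\dot H^s\cap L^\infty$ to $L^2\cap L^\infty$. So the contraction principle gives a unique maximal solution for data in $\dot H^s\cap L^\infty$. It depends continuously on the data, preserves radial symmetry and positivity, and continues as long as its norm in $\dot H^s\cap L^\infty$ stays bounded. Since $f(u)\in L^\infty_{t,\rm loc}L^2_x$, Plancherel's theorem gives $u_t,Au\in L^2_{t,\rm loc}L^2_x$, and the energy identity follows.

If $u$ is a solution, then both $v=|u|$ and $v=\max\{-u,0\}$ satisfy
\begin{equation}\label{sub}
v(t)\le e^{-hA}v(t-h)+\int_0^he^{-\tau A}v(t-\tau)^p\,d\tau\qquad(h>0).
\end{equation}

\begin{lemma}\label{le-B}
There are $\delta_1,C>0$, depending only on $n$ and $s$, with the following property. Let $v\ge0$ be bounded on $\R^n\times[t_0,t_1]$ and satisfy \eqref{sub} there. Let $B\ge0$, and suppose that $\|(v(t)-B)_+\|_{p+1}\le\delta_1$ for all $t\in[t_0,t_1]$. Then
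\[
\|v(t)\|_\infty\le C\big(B+(t-t_0)^{-\frac1{p-1}}\big).
\]
\end{lemma}

\begin{proof}
Suppose that $v\le M$ on $[t-h,t]$, where $h=M^{1-p}$. Put $g=(v-B)_+$. Then $v^p\lesssim B^p+g^p$ and $\|g^p\|_{n/s}\le\delta_1^{s/m}M^{p-s/m}$. By \eqref{sub},
\begin{align*}
\|v(t)\|_\infty&\lesssim B+\delta_1h^{-\frac m{2s}}+hB^p+h^{\frac12}\delta_1^{s/m}M^{p-s/m}\\
&=M\Big(\frac BM+\delta_1+\Big(\frac BM\Big)^p+\delta_1^{s/m}\Big).
\end{align*}
Hence $v(t)\le M/2$, provided that $\delta_1$ is small and $M\ge C_1B$ with $C_1$ large.

Start from $M_0=\sup v$, and apply this successively with $M_i=2^{-i}M_0$, as long as $M_i\ge C_1B$. We get $v(t)\le M_{i+1}$ whenever $t-t_0\ge\sum_{l\le i}M_l^{1-p}$. This sum is at most $CM_i^{1-p}$, and the lemma follows.
\end{proof}

\end{document}
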